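\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand\bM{\mathbb{M}}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cE{\mathcal{E}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\dxi{\,d_*\xi}

\begin{document}

\title[Sharp $L_p$-estimates for general measures]{Sharp $L_p$-estimates for maximal functions and singular integrals with general measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth in $p$ of the $L_p$ norms of
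\begin{equation*}
Mf=\sup_{j\in\bZ}|\mu_j*f|, \qquad T^*f=\sup_{m\leq n}\Big|\sum_{j=m}^n\sigma_j*f\Big|,
\end{equation*}
where the measures may be singular and satisfy Fourier conditions of Duoandikoetxea--Rubio de Francia type. The norms are at most $Np/(p-1)$ and $N\max\{p,p/(p-1)\}$, respectively. These orders are optimal, and $N$ does not depend on the dimension. Consequently, the lacunary spherical maximal function, as well as maximal functions and Hilbert transforms along polynomial curves, map $L\log L$ locally into $L_1$, and the Hilbert transforms take bounded compactly supported functions to exponentially integrable ones. The proof is a level set argument based on a nonlocal equation with a general L\'evy measure.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the maximal function and the maximal singular integral
\begin{equation} \label{ops}
Mf(x):=\sup_{j\in\bZ}|\mu_j*f(x)|, \qquad T^*f(x):=\sup_{m\leq n}\Big|\sum_{j=m}^n\sigma_j*f(x)\Big|,
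\end{equation}
where $\mu_j$ are probability measures and $\sigma_j$ are complex measures of mean zero on $\bR^d$. The measures need not have densities, and their scales are prescribed only through Fourier transforms (see Assumptions \ref{assM} and \ref{assT}). The model case is
\begin{equation} \label{model}
|\widehat{\mu}_j(\xi)-1|\leq \Lambda|r_{j+1}\xi|^a, \qquad |\widehat{\mu}_j(\xi)|\leq \Lambda|r_j\xi|^{-a}, \qquad \inf_{j}\frac{r_{j+1}}{r_j}>1,
\end{equation}
in which $M$ is bounded on $L_p$ for every $p>1$ by a theorem of Duoandikoetxea and Rubio de Francia \cite{DR86}.

The Hardy--Littlewood maximal function and the Hilbert transform have $L_p$ norms of order $p':=p/(p-1)$ and $p^*:=\max\{p,p'\}$, respectively. These bounds contain the classical theorems that both operators map $L\log L$ locally into $L_1$, and that the Hilbert transform of a bounded function with compact support is exponentially integrable. The problem we address is whether the same is true for \eqref{ops}.

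The following operators are typical.
\begin{enumerate}
\item The lacunary spherical maximal function, for which $\mu_j$ is the uniform distribution on the sphere of radius $2^j$.
\item The maximal function and the Hilbert transform along $P(y)=(y,y^2,\dots,y^d)$,
\begin{equation*}
\sup_{r>0}\frac{1}{2r}\int_{-r}^r|f(x-P(y))|\,dy, \qquad \mathrm{p.v.}\int_{\bR}f(x-P(y))\frac{dy}{y}.
\end{equation*}
\item The dyadic maximal function of a symmetric convex body $B$, for which $\mu_j$ is the uniform distribution on $2^jB$.
\end{enumerate}
For the $L_p$-boundedness of $(1)$ see \cite{C79,CW78}, and for that of $(2)$ see \cite{SW78}. As far as we know, the problem above was open for both, even for the circle and the parabola in the plane. In $(3)$ the issue is the dependence on $d$ and $B$. Bounds that depend only on $p>1$ are due to Bourgain \cite{B86b} and Carbery \cite{Ca86}.

Much of the work on these operators near $L_1$ deals with weak type inequalities. Christ and Stein \cite{CS87} proved a local estimate from $L\log L$ to weak $L_1$, by a method which applies to general measures with Fourier decay. Christ \cite{C88} obtained estimates from Hardy spaces to weak $L_1$ for spheres and for the parabola. Seeger, Tao, and Wright \cite{STW03,STW04} established a weak type $L\log\log L$ inequality for spheres, the parabola, and other curved hypersurfaces. For spheres, Cladek and Krause \cite{CK24} improved this to $L\log\log\log L\,(\log\log\log\log L)^{1+\varepsilon}$. A weak type $L\log L$ inequality for flat curves is given in \cite{Bez09}. All of these leave a loss in the strong type bound. As $p\to1$, the usual Littlewood--Paley argument gives the order $(p')^2$. Interpolation with \cite{STW04} gives $p'\log p'$ for curved hypersurfaces, and interpolation with \cite{CK24} gives $p'\log\log p'\,(\log\log\log p')^{1+\varepsilon}$ for spheres.

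The classical way to reach the order $p'$ is through a weak type $(1,1)$ inequality. Wright asked in \cite{GOPSS} whether Fourier decay alone implies such an inequality for $M$, or an estimate from the Hardy space to weak $L_1$. Both questions were recently answered in the negative by Cen, Hong, and Wu \cite{CHW26}; see also \cite{Z26}. Hence the classical route is not available under \eqref{model}.

We show that the classical strong type bounds hold nevertheless. First, the norms of $M$ and $T^*$ on $L_p$ are at most $Np'$ and $Np^*$, and neither order can be lowered. No curvature or compact support is required. Second, we deduce the estimate from $L\log L$ to $L_1$ and exponential integrability. Thus weak $L_1$ can be replaced by $L_1$ in the theorem of Christ and Stein. Third, $N$ depends only on the constants in the Fourier conditions. In $(1)$ and $(3)$ it is an absolute constant.

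A related argument appears in the work of Dong and Ryu \cite{DRy25} on nonlocal equations with general L\'evy measures. Their level set argument produces tail terms for which no pointwise kernel bound exists. They control these terms by a maximal function built from the L\'evy measure itself, and they bound this maximal function using only Fourier transforms, by means of \cite{DR86}. We go in the opposite direction, and no theorem of \cite{DRy25} is needed. To the measures in \eqref{ops} we attach a L\'evy measure. In our applications it is carried by finitely many lines or is a lacunary sum, in analogy with the singular examples of \cite{DRy25}. If $L$ is the corresponding nonlocal operator, we solve
\begin{equation*}
u_j-t_jLu_j=f
\end{equation*}
along a lacunary sequence $t_j$, and run a level set argument for the maximal functions $\Phi_j:=\sup_{i\geq j}u_i$. The tail terms, which measure the mass that $|\sigma_j|$ carries out of a level set, are estimated through the symbol of $L$. The new point is a dichotomy. Since $\Phi_j$ is monotone in $j$, it can lose a fixed fraction of its value only boundedly many times while it stays between $\lambda$ and $2\lambda$. At all other scales, the tail is controlled with the help of the differences $\|u_j\|_{L_p}^p-\|u_{j+1}\|_{L_p}^p$, whose sum telescopes.

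Several other ingredients have predecessors. Stopping times that balance $L_1$ and $L_2$ estimates are central in \cite{C88,STW03,STW04}. Semigroups replace averages over balls in \cite{B86a,Ca86}, stable semigroups are used for polynomial curves in \cite{P10}, and stopped pieces are regularized by a semigroup in \cite{DM99}. Lemma \ref{lem_diss} is a resolvent version of the Hardy--Stein identity (see \cite{BBL16}). A different substitute for the Calder\'on--Zygmund decomposition in high dimensions, based on partial balayage, is used in \cite{SS26}.

Section \ref{sec2} contains the assumptions and the statements. The general result, Theorem \ref{mainthm}, is proved in Section \ref{sec3}. Its applications are derived in Section \ref{sec4}, and three elementary lemmas are collected in Appendix \ref{secA}.

Let us fix some notation. We write $s_+:=\max\{s,0\}$, and $B_r$ is the Euclidean ball of radius $r$ centered at the origin. The total variation of a measure $\sigma$ is $|\sigma|$, and $\|\sigma\|:=|\sigma|(\bR^d)$. We set
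\begin{equation*}
\widehat{\sigma}(\xi):=\int e^{-i\xi\cdot y}\sigma(dy), \qquad d_*\xi:=(2\pi)^{-d}d\xi,
\end{equation*}
so that $\int|f|^2dx=\int|\widehat{f}|^2\dxi$. Integrals without a domain and the spaces $L_p$ are over $\bR^d$. Sums in $i$, $j$, or $l$ without a range are over $\bZ$, and sums in $\lambda$ are over $2^{\bZ}:=\{2^n:n\in\bZ\}$. The letter $N\geq 1$ denotes a constant which may change from line to line and never depends on $p$.

\section{Main results} \label{sec2}

Let $\nu$ be a symmetric L\'evy measure on $\bR^d$. This means that $\nu$ is a nonnegative measure, invariant under $y\mapsto-y$, with $\nu(\{0\})=0$ and $\int\min\{1,|y|^2\}\nu(dy)<\infty$. Its symbol is
\begin{equation*}
\psi(\xi):=\int(1-\cos(\xi\cdot y))\,\nu(dy).
\end{equation*}
No scaling or nondegeneracy condition is placed on $\nu$. We also fix $\Lambda\geq1$, $c>1$, and positive numbers $t_j$ such that
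\begin{equation*}
t_{j+1}\geq c\,t_j, \quad j\in\bZ.
\end{equation*}
Below, $1/0:=\infty$. The maximal function is studied under the following condition.

\begin{assumption} \label{assM}
Each $\mu_j$ is a Borel probability measure on $\bR^d$, and for all $j$ and $\xi$,
\begin{equation*}
|\widehat{\mu}_j(\xi)-1|\leq\Lambda t_{j+1}\psi(\xi), \qquad |\widehat{\mu}_j(\xi)|\leq\frac{\Lambda}{t_j\psi(\xi)}.
\end{equation*}
\end{assumption}

Its counterpart for singular integrals reads as follows.

\begin{assumption} \label{assT}
Each $\sigma_j$ is a complex Borel measure on $\bR^d$ with $\|\sigma_j\|\leq\Lambda$, and for all $j$ and $\xi$,
\begin{equation} \label{tail}
\int(1-\cos(\xi\cdot y))\,|\sigma_j|(dy)\leq\Lambda t_{j+1}\psi(\xi)
\end{equation}
and
\begin{equation} \label{decay}
|\widehat{\sigma}_j(\xi)|\leq\Lambda\min\Big\{t_{j+1}\psi(\xi),\frac{1}{t_j\psi(\xi)}\Big\}.
\end{equation}
\end{assumption}

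Here is our main theorem.

\begin{theorem} \label{mainthm}
Let $d\geq1$, $p\in(1,\infty)$, and $f\in L_p$.

$(i)$ Under Assumption \ref{assT},
\begin{equation} \label{estT}
\|T^*f\|_{L_p}\leq Np^*\|f\|_{L_p}.
\end{equation}

$(ii)$ Under Assumption \ref{assM},
\begin{equation} \label{estM}
\|Mf\|_{L_p}\leq Np'\|f\|_{L_p}.
\end{equation}
In both cases $N=N(c,\Lambda)$. In particular, $N$ is independent of $d$, $p$, and $\nu$.
\end{theorem}

The next three results make no reference to L\'evy measures. The first one contains the sharp form of the theorem of Duoandikoetxea and Rubio de Francia, since \eqref{model} corresponds to $A_j=r_jI$. It also allows nonisotropic dilations, including dilations of the kind used for flat curves in \cite{CCVWW89}.

\begin{theorem} \label{thm_dil}
Let $\alpha\in(0,1)$ and $a\in(0,1]$, and let $A_j$ be invertible real $d\times d$ matrices such that the operator norm of $A_{j+1}^{-1}A_j$ is at most $\alpha$ for all $j\in\bZ$.

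$(i)$ If $\mu_j$ are probability measures with
\begin{equation*}
|\widehat{\mu}_j(\xi)-1|\leq\Lambda|A_{j+1}^T\xi|^a, \qquad |\widehat{\mu}_j(\xi)|\leq\Lambda|A_j^T\xi|^{-a},
\end{equation*}
then \eqref{estM} holds for all $p\in(1,\infty)$ with $N=N(\alpha,a,\Lambda)$.

$(ii)$ If $\sigma_j$ are complex measures with $\|\sigma_j\|\leq\Lambda$, $\sigma_j(\bR^d)=0$, and
\begin{equation*}
\int|\xi\cdot y|^a\,|\sigma_j|(dy)\leq\Lambda|A_{j+1}^T\xi|^a, \qquad |\widehat{\sigma}_j(\xi)|\leq\Lambda|A_j^T\xi|^{-a},
\end{equation*}
then \eqref{estT} holds for all $p\in(1,\infty)$ with $N=N(\alpha,a,\Lambda)$.
\end{theorem}

\begin{corollary} \label{cor_sphere}
Let $\mu$ be the uniform distribution either on the unit sphere of $\bR^d$, $d\geq2$, or on a convex body in $\bR^d$ which is symmetric about the origin. Then for all $p\in(1,\infty)$,
\begin{equation*}
\Big\|\sup_{j\in\bZ}\int|f(\cdot-2^jy)|\,\mu(dy)\Big\|_{L_p}\leq Np'\|f\|_{L_p},
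\end{equation*}
where $N$ is an absolute constant.
\end{corollary}

To state the result for Radon transforms, let $P:\bR^n\to\bR^d$ be a polynomial map of degree at most $m$. Let $K\in C^1(\bR^n\setminus\{0\})$ satisfy
\begin{equation*}
|K(y)|\leq|y|^{-n}, \quad |\nabla K(y)|\leq|y|^{-n-1}, \quad \int_{r<|y|<R}K(y)\,dy=0 \quad (0<r<R).
\end{equation*}
We define
\begin{align*}
M_Pf(x)&:=\sup_{r>0}\frac{1}{|B_r|}\int_{B_r}|f(x-P(y))|\,dy,\\
H_P^*f(x)&:=\sup_{0<r<R}\Big|\int_{r<|y|<R}f(x-P(y))K(y)\,dy\Big|.
\end{align*}

\begin{theorem} \label{thm_radon}
There is $N=N(m,n)$ such that for all $p\in(1,\infty)$ and $f\in L_p$,
\begin{equation*}
\|M_Pf\|_{L_p}\leq Np'\|f\|_{L_p}, \qquad \|H_P^*f\|_{L_p}\leq Np^*\|f\|_{L_p}.
\end{equation*}
\end{theorem}

At the two ends of the $L_p$ scale we obtain the following inequalities.

\begin{corollary} \label{cor_end}
Let $\cT$ be any of the operators in Theorems \ref{mainthm}, \ref{thm_dil}, \ref{thm_radon}, or Corollary \ref{cor_sphere}. With $N$ depending only on the parameters listed there, the following hold.

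$(i)$ For every $\lambda>0$ and every measurable $f$ for which the right-hand side is finite,
\begin{equation*}
\int(\cT f-\lambda)_+\,dx\leq N\int|f|\log\Big(1+\frac{|f|}{\lambda}\Big)dx.
\end{equation*}
In particular, $\int_E\cT f\,dx\leq|E|+N\int|f|\log(1+|f|)\,dx$ for every measurable set $E$.

$(ii)$ If $|E|<\infty$ and $|f|\leq1_E$, then
\begin{equation*}
|\{\cT f>s\}|\leq e^{-s/N}|E| \quad\text{for all } s\geq N.
\end{equation*}
\end{corollary}

\begin{remark}
The order $p'$ is attained by the dyadic dilates $\mu_j$ of every probability measure $\mu\neq\delta_0$. To see this, choose $r>0$ such that $\eta:=\mu(\{r\leq|y|<2r\})>0$, and let $f=1_{B_{r/2}}$. For $j\geq0$, the integral of $\mu_j*f$ over $\{2^{j-1}r<|x|<2^{j+2}r\}$ is at least $\eta|B_{r/2}|$. Each point lies in at most three of these annuli, so H\"older's inequality gives
\begin{equation*}
\|Mf\|_{L_p}^p\geq\frac{\eta^p}{3}\sum_{j\geq0}2^{-(j+3)d(p-1)}\|f\|_{L_p}^p.
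\end{equation*}
Since $(p-1)^{1-1/p}$ is bounded below on $(1,2]$, the norm of $M$ is at least $p'/N(d,\eta)$ for these $p$.

The order $p^*$ is optimal as well. Take $n=1$, $K(y)=1/y$, and any $P$ whose first component is $y$. Fix a truncation, apply it to $g(x_1)1_{|x'|<\rho}$, where $x=(x_1,x')$, and let $\rho\to\infty$. This shows that the norm of $H_P^*$ is at least that of the Hilbert transform on the line, which is comparable to $p^*$ by \cite{P72}.
\end{remark}

\begin{remark}
In \cite{DRy25}, the tail maximal operators $\mathbb{T}_\kappa$, $\kappa\in(0,1)$, are dominated pointwise by maximal functions satisfying \eqref{model} uniformly in $\kappa$. Theorem \ref{thm_dil} therefore shows that their $L_p$ norms are $O(p')$, uniformly in $\kappa$.
\end{remark}

\section{Estimates for operators with general measures} \label{sec3}

In this section $N=N(c,\Lambda)$. Until the last step of the proof of Theorem \ref{mainthm}, we suppose that Assumption \ref{assT} holds and that only finitely many $\sigma_j$ are nonzero. The latter restriction is harmless by the monotone convergence theorem, because the assumption survives when some $\sigma_j$ are replaced by zero.

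The operator and the bilinear form associated with $\nu$ are
\begin{align*}
Lu(x)&:=\frac12\int\big(u(x+y)+u(x-y)-2u(x)\big)\,\nu(dy),\\
\cE(u,v)&:=\frac12\iint\big(u(x+y)-u(x)\big)\big(v(x+y)-v(x)\big)\,dx\,\nu(dy).
\end{align*}
The Fourier multiplier of $L$ is $-\psi$. For real $u\in L_2$, the Plancherel theorem gives
\begin{equation} \label{form}
\cE(u):=\cE(u,u)=\int\psi|\widehat{u}|^2\dxi\in[0,\infty].
\end{equation}

By the L\'evy--Khintchine theorem (see \cite{Sato}), there is a weakly continuous convolution semigroup of symmetric probability measures $\pi_s$ with $\widehat{\pi}_s=e^{-s\psi}$. Put
\begin{equation*}
\rho_j:=\int_0^\infty e^{-s}\pi_{st_j}\,ds, \qquad R_jf:=\rho_j*f, \qquad k_j:=\widehat{\rho}_j=\frac{1}{1+t_j\psi}.
\end{equation*}
Then $\rho_j$ is a symmetric probability measure, and $R_j=(1-t_jL)^{-1}$. Comparing multipliers, we find the resolvent identity
\begin{equation} \label{resolvent}
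t_jR_j=t_iR_i+(t_j-t_i)R_iR_j.
\end{equation}
The role of the Hardy--Littlewood maximal function will be played by
\begin{equation*}
\bM f:=\sup_{j\in\bZ}R_j|f|.
\end{equation*}
An integration by parts shows that $R_j|f|$ is an average of the means $s^{-1}\int_0^s\pi_r*|f|\,dr$, $s>0$. Convolution with $\pi_r$ is a contraction on $L_1$ and on $L_\infty$. By the Hopf--Dunford--Schwartz theorem \cite[Theorem VIII.7.7]{DS58}, the supremum of these means has $L_p$ norm at most $2(p')^{1/p}\|f\|_{L_p}$. Hence
\begin{equation} \label{hopf}
\|\bM f\|_{L_p}\leq2(p')^{1/p}\|f\|_{L_p}, \quad p\in(1,\infty).
\end{equation}

\subsection{An estimate for $p=2$}

We need an $L_2$ estimate in which the function is allowed to change with the scale. Define
\begin{equation} \label{weights}
w_j:=\min\Big\{1,\,t_{j+1}\psi,\,\frac{1}{t_j\psi}\Big\}, \qquad e_{ij}:=1_{i\leq j}-k_i.
\end{equation}
Assumption \ref{assT} gives $|\widehat{\sigma}_j|\leq\Lambda w_j$. For a sequence $g=(g_j)_{j\in\bZ}$ in $L_2$, set
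\begin{equation*}
\cS g:=\sup_{m\leq n}\Big|\sum_{j=m}^n\sigma_j*g_j\Big|, \qquad \cQ(g):=\sum_j\int w_j|\widehat{g}_j|^2\dxi.
\end{equation*}
Note that $\cQ^{1/2}$ satisfies the triangle inequality.

\begin{prop} \label{prop2}
For every sequence $g$ in $L_2$, we have $\|\cS g\|_{L_2}^2\leq N\cQ(g)$.
\end{prop}

\begin{proof}
Let $S:=\sum_j\sigma_j*g_j$ and $S_i:=\sum_{j\geq i}\sigma_j*g_j$. Then
\begin{equation} \label{cotlar}
\cS g\leq2\sup_i|S_i|\leq2\bM S+2\sup_i|S_i-R_iS|.
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{A1}, $|\widehat{S}|^2\leq N\sum_jw_j|\widehat{g}_j|^2$. Together with \eqref{hopf}, this yields $\|\bM S\|_{L_2}^2\leq N\cQ(g)$.

The Fourier transform of $S_i-R_iS$ equals $\sum_je_{ij}\widehat{\sigma}_j\widehat{g}_j$. By \eqref{A2} and $k_i\leq1$, its modulus is at most
\begin{equation*}
\Lambda\sum_jc^{(1-|i-j|)/2}w_j^{1/2}|\widehat{g}_j|.
\end{equation*}
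Young's inequality on $\bZ$ now gives $\sum_i\|S_i-R_iS\|_{L_2}^2\leq N\cQ(g)$, which takes care of the last term in \eqref{cotlar}.
\end{proof}

\subsection{Auxiliary estimates}

Throughout this subsection, $f\in C_c^\infty(\bR^d)$ is nonnegative. We write
\begin{equation*}
u_j:=R_jf, \qquad v_j:=R_{j+1}u_j, \qquad \Phi_j:=\sup_{i\geq j}u_i.
\end{equation*}
The functions $\Phi_j$ are Borel, bounded by $\|f\|_{L_\infty}$, and nonincreasing in $j$. As $j\to-\infty$, they increase to $\bM f$. Moreover $f\leq\bM f$, because $\rho_j\to\delta_0$ weakly as $j\to-\infty$. If $0\leq g\leq f$, then the positivity of $R_j$ gives
\begin{equation} \label{energy}
\int k_j|\widehat{g}|^2\dxi=\int g\,R_jg\,dx\leq\int g\,u_j\,dx\leq\int g\,\Phi_j\,dx.
\end{equation}
For $\lambda>0$, let
\begin{equation*}
h_j^\lambda:=f1_{\Phi_j\leq\lambda}, \qquad I(\lambda):=\int f\min\{\bM f,\lambda\}\,dx.
\end{equation*}
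The first lemma says that, as far as $\cQ$ is concerned, the sequence $h^\lambda=(h_j^\lambda)_{j\in\bZ}$ behaves like a single function bounded by $\lambda$.

\begin{lemma} \label{lem_stop}
For every $\lambda>0$, we have $\cQ(h^\lambda)\leq NI(\lambda)$.
\end{lemma}

\begin{proof}
Put $f_*:=f1_{\bM f\leq\lambda}$ and $f_i:=f1_{\Phi_i\leq\lambda<\Phi_{i-1}}$. By the monotonicity of $\Phi_j$,
\begin{equation*}
h_j^\lambda=f_*+\sum_{i\leq j}f_i, \qquad \sum_if_i\leq f1_{\bM f>\lambda}.
\end{equation*}
It follows from this and $f\leq\bM f$ that
\begin{equation} \label{stop1}
\|f_*\|_{L_2}^2+\sum_i\int f_i\Phi_i\,dx\leq I(\lambda).
\end{equation}

We regularize each $f_i$ at its own scale and set $G:=\sum_iR_if_i$, a series of nonnegative functions which converges in $L_1$. For $i<j$, \eqref{resolvent} implies $R_jR_if_i\leq\frac{c}{c-1}R_jf_i$. Therefore
\begin{equation*}
\sum_{i<j}R_jR_if_i\leq\frac{c}{c-1}u_j\leq\frac{c}{c-1}\Phi_j \quad\text{for each } j.
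\end{equation*}
Since $k_i^2\leq k_i$, \eqref{energy} shows that $\|R_if_i\|_{L_2}^2\leq\int f_i\Phi_i\,dx$. Using the symmetry of $R_j$ and \eqref{stop1}, we obtain
\begin{equation} \label{stop2}
\|G\|_{L_2}^2=\sum_i\|R_if_i\|_{L_2}^2+2\sum_j\int f_j\sum_{i<j}R_jR_if_i\,dx\leq NI(\lambda).
\end{equation}

Next, by the definition of $e_{ij}$,
\begin{equation*}
\widehat{h_j^\lambda}=\widehat{f}_*+\widehat{G}+\sum_ie_{ij}\widehat{f}_i,
\end{equation*}
where the series converges uniformly because $\sum_i\|f_i\|_{L_1}<\infty$. Thus, by \eqref{A2},
\begin{equation*}
w_j^{1/2}\big|\widehat{h_j^\lambda}\big|\leq w_j^{1/2}\big|\widehat{f}_*+\widehat{G}\big|+\sum_ic^{(1-|i-j|)/2}k_i^{1/2}|\widehat{f}_i|.
\end{equation*}
We square, sum in $j$, and integrate. By \eqref{A1} and Young's inequality on $\bZ$,
\begin{equation*}
\cQ(h^\lambda)\leq N\|f_*+G\|_{L_2}^2+N\sum_i\int k_i|\widehat{f}_i|^2\dxi.
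\end{equation*}
The right-hand side is at most $NI(\lambda)$ by \eqref{energy}, \eqref{stop1}, and \eqref{stop2}.
\end{proof}

Let $\theta:=(1-c^{-1})/2$ and $\beta_i:=t_i/t_{i+1}$. Then \eqref{resolvent} takes the form
\begin{equation} \label{convex}
u_{i+1}=\beta_iu_i+(1-\beta_i)v_i, \qquad 0<\beta_i\leq1-2\theta.
\end{equation}
Our cutoff functions will be built from the $v_i$. For $\lambda>0$ and $s\geq0$, define
\begin{equation} \label{chi}
\chi_\lambda(s):=\min\Big\{1,\Big(\frac{2s}{\theta\lambda}-1\Big)_+\Big\}, \qquad D(\lambda):=\sum_it_{i+1}\cE(\chi_\lambda(v_i)).
\end{equation}
Thus $\chi_\lambda=0$ on $[0,\theta\lambda/2]$ and $\chi_\lambda=1$ on $[\theta\lambda,\infty)$.

\begin{lemma} \label{lem_diss}
For $p\in(1,2]$,
\begin{equation*}
\sum_\lambda\lambda^pD(\lambda)\leq\frac{N}{p-1}\|f\|_{L_p}^p.
\end{equation*}
\end{lemma}

\begin{proof}
The function $v_i$ is the convolution of $f$ with a probability measure. Hence it is nonnegative and smooth, and all of its derivatives are bounded and integrable. It solves
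\begin{equation*}
v_i-t_{i+1}Lv_i=u_i.
\end{equation*}
By the convexity of $s\mapsto s^p$ and Lemma \ref{lemA3},
\begin{equation*}
\|u_i\|_{L_p}^p-\|v_i\|_{L_p}^p\geq p\int v_i^{p-1}(u_i-v_i)\,dx=p\,t_{i+1}\cE(v_i,v_i^{p-1})\geq0.
\end{equation*}
Applying convexity once more, this time to \eqref{convex}, we get
\begin{equation*}
\|u_i\|_{L_p}^p-\|u_{i+1}\|_{L_p}^p\geq(1-\beta_i)\big(\|u_i\|_{L_p}^p-\|v_i\|_{L_p}^p\big)\geq2\theta\,t_{i+1}\cE(v_i,v_i^{p-1}).
\end{equation*}
The left-hand side telescopes, and $\|u_i\|_{L_p}\leq\|f\|_{L_p}$. Consequently,
\begin{equation} \label{telescope}
\sum_it_{i+1}\cE(v_i,v_i^{p-1})\leq\frac{1}{2\theta}\|f\|_{L_p}^p.
\end{equation}
On the other hand, Lemma \ref{lemA2}, used for the values $v_i(x)$ and $v_i(x+y)$ and integrated against $dx\,\nu(dy)$, gives
\begin{equation*}
\sum_\lambda\lambda^p\cE(\chi_\lambda(v_i))\leq\frac{N}{p-1}\cE(v_i,v_i^{p-1}).
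\end{equation*}
To finish, multiply by $t_{i+1}$, sum in $i$, and use \eqref{telescope}.
\end{proof}

We turn to the tail terms. For $\lambda>0$, let
\begin{equation*}
g_j^\lambda:=h_j^{2\lambda}-h_j^\lambda=f1_{\lambda<\Phi_j\leq2\lambda}, \qquad \Omega_\lambda:=\{\bM f>\theta^2\lambda\},
\end{equation*}
and
\begin{equation*}
V_\lambda:=1_{\Omega_\lambda^c}\sum_j|\sigma_j|*g_j^\lambda.
\end{equation*}
The set $\Omega_\lambda$ has finite measure by \eqref{hopf}.

\begin{lemma} \label{lem_tail}
For every $\lambda>0$,
\begin{equation*}
\|V_\lambda\|_{L_1}\leq N\lambda^{-1}I(\lambda)+N\lambda D(\lambda).
\end{equation*}
\end{lemma}

\begin{proof}
We split $g_j^\lambda=a_j+b_j$, where
\begin{equation*}
a_j:=g_j^\lambda1_{\Phi_{j+1}>(1-\theta)\Phi_j}, \qquad b_j:=g_j^\lambda1_{\Phi_{j+1}\leq(1-\theta)\Phi_j},
\end{equation*}
and treat the two parts separately.

\vspace{1mm}
$(1)$ The contribution of $b_j$.

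Fix $x$, and suppose that $b_j(x)\neq0$ for indices $j_1<\dots<j_q$. Since $\Phi_j(x)$ is nonincreasing,
\begin{equation*}
\lambda<\Phi_{j_q}(x)\leq(1-\theta)^{q-1}\Phi_{j_1}(x)\leq2\lambda(1-\theta)^{q-1}.
\end{equation*}
Hence $q\leq N$, so that $\sum_jb_j\leq Nf1_{\bM f>\lambda}$ and
\begin{equation} \label{bL1}
\sum_j\|b_j\|_{L_1}\leq N\lambda^{-1}I(\lambda).
\end{equation}
As $\|\sigma_j\|\leq\Lambda$, the same bound holds for $\sum_j\||\sigma_j|*b_j\|_{L_1}$.

\vspace{1mm}
$(2)$ The contribution of $a_j$.

By $w_j\leq2k_j$, \eqref{energy}, and \eqref{bL1},
\begin{equation*}
\cQ(b)\leq2\sum_j\int b_j\Phi_j\,dx\leq4\lambda\sum_j\|b_j\|_{L_1}\leq NI(\lambda).
\end{equation*}
Since $a=h^{2\lambda}-h^\lambda-b$ and $I(2\lambda)\leq2I(\lambda)$, Lemma \ref{lem_stop} yields
\begin{equation} \label{Qa}
\cQ(a)\leq NI(\lambda).
\end{equation}

Define $\zeta_j:=\sup_{i\geq j}\chi_\lambda(v_i)$, which takes values in $[0,1]$. We claim that
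\begin{equation} \label{zeta}
\zeta_j=1 \ \text{ on } \{a_j\neq0\}, \qquad \zeta_j=0 \ \text{ on } \Omega_\lambda^c, \qquad \sum_jt_{j+1}\cE(\zeta_j)\leq ND(\lambda).
\end{equation}
Indeed, taking the supremum over $i\geq j$ in \eqref{convex}, we find
\begin{equation*}
\Phi_{j+1}\leq(1-2\theta)\Phi_j+\sup_{i\geq j}v_i.
\end{equation*}
Where $a_j\neq0$, this forces $\sup_{i\geq j}v_i>\theta\Phi_j>\theta\lambda$, which proves the first assertion. By \eqref{convex} again, $2\theta v_i\leq u_{i+1}\leq\bM f$. Hence $v_i\leq\theta\lambda/2$ on $\Omega_\lambda^c$ for all $i$, which proves the second. In particular, $\zeta_j\in L_2$. For the third, we use
\begin{equation*}
|\zeta_j(x+y)-\zeta_j(x)|^2\leq\sum_{i\geq j}\big|\chi_\lambda(v_i(x+y))-\chi_\lambda(v_i(x))\big|^2
\end{equation*}
together with $\sum_{j\leq i}t_{j+1}\leq\frac{c}{c-1}t_{i+1}$.

Now let $m_j$ be the sum of $|\sigma_j|$ and its reflection in the origin. By \eqref{tail} and $\|\sigma_j\|\leq\Lambda$,
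\begin{equation*}
0\leq\|m_j\|-\widehat{m}_j(\xi)=2\int(1-\cos(\xi\cdot y))\,|\sigma_j|(dy)\leq4\Lambda\min\{1,t_{j+1}\psi(\xi)\}.
\end{equation*}
The first two properties in \eqref{zeta} and the Plancherel theorem give
\begin{align*}
\int_{\Omega_\lambda^c}|\sigma_j|*a_j\,dx&\leq\int(m_j*a_j)(1-\zeta_j)\,dx=\int\big(\|m_j\|a_j-m_j*a_j\big)\zeta_j\,dx\\
&\leq4\Lambda\int\min\{1,t_{j+1}\psi\}\,|\widehat{a}_j|\,|\widehat{\zeta}_j|\dxi.
\end{align*}
By \eqref{A3} and \eqref{form}, the last expression is at most
\begin{equation*}
2\Lambda\lambda^{-1}\int w_j|\widehat{a}_j|^2\dxi+2\Lambda\lambda\,t_{j+1}\cE(\zeta_j).
\end{equation*}
Summing in $j$ and using \eqref{Qa} and \eqref{zeta}, we obtain the required bound.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}

\begin{proof}[Proof of Theorem \ref{mainthm}]
\textbf{1.} We begin with \eqref{estT} for $p\in(1,3/2]$. As only finitely many $\sigma_j$ are nonzero, the sublinear operator $T^*$ is continuous on $L_p$. By splitting $f$ into four nonnegative parts and approximating, we may assume that $f\in C_c^\infty(\bR^d)$ and $f\geq0$. Then $F:=T^*f$ is bounded. With $U_\lambda:=\cS h^\lambda$, we claim the pointwise inequality
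\begin{equation} \label{pointwise}
F^p\leq\theta^{-2p}(\bM f)^p+2\sum_\lambda\lambda^{p-2}U_\lambda^2+2\sum_\lambda\lambda^{p-1}V_\lambda.
\end{equation}

There is nothing to prove unless $F(x)>\theta^{-2}\bM f(x)$. At such a point, choose $\lambda\in2^{\bZ}$ with $\lambda/2<F(x)\leq\lambda$. Then $x\notin\Omega_{\lambda'}$ for all $\lambda'\in2^{\bZ}$ with $\lambda'\geq\lambda$. For each $j$, we have $f=h_j^\lambda+\sum_{\lambda'\geq\lambda}g_j^{\lambda'}$. Therefore, at $x$,
\begin{equation*}
F\leq U_\lambda+\sum_{\lambda'\geq\lambda}V_{\lambda'}\leq\frac{\lambda}{4}+\frac{U_\lambda^2}{\lambda}+\sum_{\lambda'\geq\lambda}V_{\lambda'}.
\end{equation*}
The term $\lambda/4\leq F/2$ can be moved to the left. Multiplying by $F^{p-1}\leq\lambda^{p-1}\leq(\lambda')^{p-1}$, we arrive at \eqref{pointwise}.

Proposition \ref{prop2} and Lemma \ref{lem_stop} give $\|U_\lambda\|_{L_2}^2\leq NI(\lambda)$. We integrate \eqref{pointwise} and apply this bound and Lemma \ref{lem_tail} to get
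\begin{equation} \label{three}
\|F\|_{L_p}^p\leq N\|\bM f\|_{L_p}^p+N\sum_\lambda\lambda^{p-2}I(\lambda)+N\sum_\lambda\lambda^pD(\lambda).
\end{equation}
By \eqref{hopf} and Lemma \ref{lem_diss}, the first and third terms are at most $N(p-1)^{-1}\|f\|_{L_p}^p$. As for the second, for $s\geq0$ and $p\in(1,3/2]$,
\begin{equation*}
\sum_\lambda\lambda^{p-2}\min\{s,\lambda\}\leq\Big(\frac{1}{1-2^{1-p}}+\frac{1}{1-2^{p-2}}\Big)s^{p-1}\leq\frac{N}{p-1}s^{p-1}.
\end{equation*}
Hence, by H\"older's inequality and \eqref{hopf},
\begin{equation*}
\sum_\lambda\lambda^{p-2}I(\lambda)\leq\frac{N}{p-1}\int f\,(\bM f)^{p-1}dx\leq\frac{N}{p-1}\,2^{p-1}(p')^{1/p'}\|f\|_{L_p}^p.
\end{equation*}
Since $(p')^{1/p'}\leq2$, \eqref{three} becomes $\|F\|_{L_p}^p\leq N(p-1)^{-1}\|f\|_{L_p}^p$. This implies \eqref{estT}.

\textbf{2.} Let $p\geq3$ and $Tf:=\sum_j\sigma_j*f$. The adjoint of $T$ is given by the reflected conjugate measures, which also satisfy Assumption \ref{assT}. By \textbf{1} and duality, $\|Tf\|_{L_p}\leq Np\|f\|_{L_p}$. Using \eqref{cotlar} with $g_j=f$ for all $j$, we have
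\begin{equation*}
T^*f\leq2\bM(Tf)+2\sum_lW_lf, \qquad W_lf:=\sup_i\big|(1_{l\geq0}-R_i)(\sigma_{i+l}*f)\big|.
\end{equation*}
The norm of $W_l$ on $L_\infty$ is at most $2\Lambda$. Its norm on $L_2$ is at most $Nc^{-|l|/2}$, because \eqref{A1} and \eqref{A2} give
\begin{equation*}
\sum_i|e_{i,i+l}\,\widehat{\sigma}_{i+l}|^2\leq\Lambda^2c^{1-|l|}\sum_iw_{i+l}\leq Nc^{-|l|}.
\end{equation*}
After linearizing the supremum, the Riesz--Thorin theorem yields $\|W_lf\|_{L_p}\leq Nc^{-|l|/p}\|f\|_{L_p}$. Since $\sum_lc^{-|l|/p}\leq Np$, this and \eqref{hopf} prove \eqref{estT} for $p\geq3$. The range $3/2<p<3$ follows by interpolation, and $(i)$ is established.

\textbf{3.} Finally, let Assumption \ref{assM} hold, and put $\sigma_j:=\mu_j-\rho_j$. We have
\begin{equation*}
|\sigma_j|\leq\mu_j+\rho_j, \qquad 0\leq1-k_j\leq t_j\psi, \qquad k_j\leq\frac{1}{t_j\psi}.
\end{equation*}
Hence Assumption \ref{assT} is satisfied with $\Lambda+1$ in place of $\Lambda$. Since $Mf\leq T^*f+\bM f$, \eqref{estM} for $p\in(1,2]$ follows from $(i)$ and \eqref{hopf}. For $p>2$, we interpolate between $L_2$ and the trivial bound $\|Mf\|_{L_\infty}\leq\|f\|_{L_\infty}$.
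\end{proof}

\section{Dilations, Radon transforms, and endpoint inequalities} \label{sec4}

Each application of Theorem \ref{mainthm} comes down to a choice of $\nu$. For Theorem \ref{thm_dil} we take a lacunary sum of Gaussian measures.

\begin{proof}[Proof of Theorem \ref{thm_dil}]
Let $c:=\alpha^{-a}$, $t_j:=c^j$, and $z_j(\xi):=|A_j^T\xi|$. Then $c\alpha^2<1$. Also $z_j\leq\alpha z_{j+1}$, since $A_j^T=(A_{j+1}^{-1}A_j)^TA_{j+1}^T$. Let $\gamma_i$ be the Gaussian measure with $\widehat{\gamma}_i=e^{-z_i^2}$, and set
\begin{equation*}
\nu:=\sum_ic^{-i}\gamma_i, \qquad\text{so that}\qquad \psi=\sum_ic^{-i}\big(1-e^{-z_i^2}\big).
\end{equation*}
For $i<0$, the second moment of $\gamma_i$ is at most $\alpha^{2|i|}$ times that of $\gamma_0$. Hence $\nu$ is a symmetric L\'evy measure.

Fix $\xi\neq0$, and let $q$ be the least integer with $z_q\geq1$. Then $z_j\geq\alpha^{q-j}$ for $j\geq q$, and $z_j\leq\alpha^{q-1-j}$ for $j<q$. It follows that
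\begin{equation*}
(1-e^{-1})c^{-q}\leq\psi(\xi)\leq\sum_{i\geq q}c^{-i}+\sum_{i<q}c^{-i}\alpha^{2(q-1-i)}\leq N(\alpha,a)c^{-q}.
\end{equation*}
Thus $t_j\psi$ is comparable to $c^{j-q}$, and for every $j$,
\begin{equation} \label{compare}
\min\{1,z_j^a\}\leq c^{j+1-q}\leq Nt_j\psi, \qquad \min\{1,z_j^{-a}\}\leq c^{q-j}\leq\frac{N}{t_j\psi}.
\end{equation}
In case $(i)$, \eqref{compare} and $|\widehat{\mu}_j|\leq1$ imply Assumption \ref{assM} with a constant $N(\alpha,a,\Lambda)$. In case $(ii)$, both $|\widehat{\sigma}_j(\xi)|$ and the left-hand side of \eqref{tail} are bounded by
\begin{equation*}
\int|e^{-i\xi\cdot y}-1|\,|\sigma_j|(dy)\leq2\Lambda\min\{1,z_{j+1}^a\},
\end{equation*}
and $|\widehat{\sigma}_j|\leq\Lambda\min\{1,z_j^{-a}\}$. So \eqref{compare} implies Assumption \ref{assT}. Theorem \ref{mainthm} now gives both assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sphere}]
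Let $A$ be the positive square root of the covariance matrix of $\mu$. Then $|\widehat{\mu}(\xi)-1|\leq\int|\xi\cdot y|\,\mu(dy)\leq|A\xi|$.

For a symmetric convex body, Bourgain \cite{B86a} proved that $|\widehat{\mu}(\xi)|\leq N|A\xi|^{-1}$ with an absolute constant $N$. For the sphere, $A=d^{-1/2}I$. If $d\geq3$, its one-dimensional marginals have the density $c_d(1-s^2)^{(d-3)/2}$ on $(-1,1)$, where
\begin{equation*}
c_d=\frac{\Gamma(d/2)}{\sqrt{\pi}\,\Gamma((d-1)/2)}\leq\sqrt{d}.
\end{equation*}
This density has total variation $2c_d$ on $\bR$, and so $|\widehat{\mu}(\xi)|\leq2|A\xi|^{-1}$. If $d=2$, then $|\widehat{\mu}(\xi)|=|J_0(|\xi|)|\leq N|A\xi|^{-1/2}$, where $J_0$ is the Bessel function.

Since $|\widehat{\mu}|\leq1$, in all cases Theorem \ref{thm_dil} $(i)$ applies with $A_j=2^jA$, $\alpha=a=1/2$, and an absolute constant $\Lambda$.
\end{proof}

For polynomial maps we use a L\'evy measure carried by the lines spanned by the coefficients.

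\begin{proof}[Proof of Theorem \ref{thm_radon}]
In this proof $N=N(m,n)$. After a translation, we may write $P(y)=\sum_{1\leq|\gamma|\leq m}b_\gamma y^\gamma$ with $b_\gamma\in\bR^d$. Put
\begin{equation*}
\psi(\xi):=\sum_{1\leq|\gamma|\leq m}|b_\gamma\cdot\xi|^{1/(m|\gamma|)}, \qquad t_j:=2^{j/m}.
\end{equation*}
For $b\neq0$ and $\tau\in(0,1]$, the function $|b\cdot\xi|^\tau$ is a constant multiple of the symbol of the image of $|s|^{-1-\tau}ds$ under $s\mapsto sb$. Hence $\psi$ is the symbol of a symmetric L\'evy measure. Let $Z_j:=\sum_\gamma2^{j|\gamma|}|b_\gamma\cdot\xi|$. Since $t_j\psi=\sum_\gamma(2^{j|\gamma|}|b_\gamma\cdot\xi|)^{1/(m|\gamma|)}$, we have
\begin{equation} \label{Z}
\min\{1,Z_j\}\leq t_j\psi\leq N\max\{1,Z_j\}^{1/m}.
\end{equation}

Let $\mu_j$ and $\sigma_j$ be the images under $P$ of $|B_{2^j}|^{-1}1_{B_{2^j}}dy$ and of $K(y)1_{2^{j-1}<|y|<2^j}\,dy$, respectively. Then $|\sigma_j|\leq N\mu_j$ and $\sigma_j(\bR^d)=0$. As $|\xi\cdot P(y)|\leq Z_j$ on $B_{2^j}$,
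\begin{equation} \label{lowP}
|\widehat{\mu}_j(\xi)-1|+|\widehat{\sigma}_j(\xi)|+\int(1-\cos(\xi\cdot x))\,|\sigma_j|(dx)\leq N\min\{1,Z_j\}.
\end{equation}
We recall the van der Corput estimate \cite[Proposition 2.1]{SW01}. If $Q=\sum_{1\leq|\gamma|\leq m}q_\gamma y^\gamma$ is a real polynomial, $\varphi\in C^1(B_1)$, and $U\subset B_1$ is convex, then
\begin{equation*}
\Big|\int_Ue^{iQ(y)}\varphi(y)\,dy\Big|\leq N\Big(\sum_\gamma|q_\gamma|\Big)^{-1/m}\sup_{B_1}\big(|\varphi|+|\nabla\varphi|\big).
\end{equation*}
We apply it to $Q(y)=-\xi\cdot P(2^jy)$. For $\mu_j$, we take $U=B_1$ and a constant $\varphi$. For $\sigma_j$, we subtract the integrals over $B_1$ and $B_{1/2}$ with $\varphi(y)=2^{jn}K(2^jy)\eta(y)$, where $\eta$ is a fixed smooth function equal to $0$ on $B_{1/4}$ and to $1$ outside $B_{1/2}$. This gives
\begin{equation} \label{highP}
|\widehat{\mu}_j(\xi)|+|\widehat{\sigma}_j(\xi)|\leq N\max\{1,Z_j\}^{-1/m}.
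\end{equation}
By \eqref{Z}--\eqref{highP}, Assumptions \ref{assM} and \ref{assT} hold with $c=2^{1/m}$ and $\Lambda=N$. Since
\begin{equation*}
M_Pf\leq2^nM|f|, \qquad H_P^*f\leq T^*f+NM_Pf,
\end{equation*}
both estimates follow from Theorem \ref{mainthm}.
\end{proof}

The last proof is the extrapolation argument of Yano \cite{Y51}, arranged so that no dependence on $d$ enters.

\begin{proof}[Proof of Corollary \ref{cor_end}]
We use only that $\cT$ is positively homogeneous and countably subadditive, and that its norm on $L_p$ is at most $N_0p^*$ for some $N_0$ independent of $p$.

$(i)$ By homogeneity, let $\lambda=1$. Put $f_0:=f1_{|f|\leq1}$ and $f_n:=f1_{2^{n-1}<|f|\leq2^n}$ for $n\geq1$. Then $f_0\in L_2$, and $\sum_{n\geq1}f_n$ converges absolutely in $L_1$. Let $\varepsilon_n:=2^{-n-1}$ and $p_n:=1+1/(n+1)$, so that $\sum_{n\geq0}\varepsilon_n=1$ and $\varepsilon_n^{1-p_n}=2$. Since $(s-\varepsilon)_+\leq\varepsilon^{1-p}s^p$,
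\begin{align*}
\int(\cT f-1)_+\,dx&\leq\sum_{n\geq0}\int(\cT f_n-\varepsilon_n)_+\,dx\leq2\sum_{n\geq0}\big(N_0(n+2)\big)^{p_n}\int|f_n|^{p_n}dx\\
&\leq N\sum_{n\geq0}(n+1)\int|f_n|^{p_n}dx.
\end{align*}
It remains to note that $(n+1)|f_n|^{p_n}\leq N|f_n|\log(1+|f_n|)$ for every $n\geq0$.

$(ii)$ For $p\geq2$, Chebyshev's inequality gives $|\{\cT f>s\}|\leq(N_0p/s)^p|E|$. If $s\geq2eN_0$, we may take $p=s/(eN_0)$, and the assertion follows with $N=2eN_0$.
\end{proof}

\appendix

\section{Elementary lemmas} \label{secA}

The functions $w_j$ and $e_{ij}$ were defined in \eqref{weights}, and $k_j=(1+t_j\psi)^{-1}$.

\begin{lemma}
For all $i,j\in\bZ$, the following hold at every point of $\bR^d$:
\begin{gather}
\sum_lw_l\leq1+\frac{2c}{c-1}, \qquad w_j\leq2k_j, \label{A1}\\
w_je_{ij}^2\leq c^{1-|i-j|}k_i, \label{A2}\\
\min\{1,t_{j+1}\psi\}^2\leq w_j\,t_{j+1}\psi. \label{A3}
\end{gather}
\end{lemma}

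\begin{proof}
Where $\psi=0$, all $w_j$ vanish and the inequalities are trivial. Let $\psi>0$, and choose $q$ with $t_q\psi\leq1<t_{q+1}\psi$. Then $w_l\leq c^{1-|l-q|}$ for $l\neq q$, and $w_q\leq 1$. This gives the first part of \eqref{A1}. The second part follows from $\min\{1,1/z\}\leq2/(1+z)$.

If $i\leq j$, then $e_{ij}=t_i\psi k_i\in[0,1]$, and so
\begin{equation*}
w_je_{ij}^2\leq\frac{t_i\psi k_i}{t_j\psi}\leq c^{i-j}k_i.
\end{equation*}
If $i>j$, then $e_{ij}=-k_i$, and so
\begin{equation*}
w_je_{ij}^2\leq t_{j+1}\psi\,\frac{k_i}{t_i\psi}\leq c^{j+1-i}k_i.
\end{equation*}
This proves \eqref{A2}. Finally, with $z=t_{j+1}\psi$, we have $\min\{1,z\}^2/z=\min\{z,1/z\}\leq w_j$, which is \eqref{A3}.
\end{proof}

\begin{lemma} \label{lemA2}
Let $p\in(1,2]$, and let $\chi_\lambda$ be given by \eqref{chi}. For $r,s\geq0$,
\begin{equation*}
\sum_\lambda\lambda^p|\chi_\lambda(s)-\chi_\lambda(r)|^2\leq\frac{N(\theta)}{p-1}(s-r)(s^{p-1}-r^{p-1}).
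\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $r<s$. Since $s^{p-1}-r^{p-1}\geq(p-1)s^{p-2}(s-r)$, it is enough to bound the sum by $N(\theta)s^{p-2}(s-r)^2$. A term vanishes unless $r<\theta\lambda<2s$.

If $r\leq s/2$, the sum is at most $2(2s/\theta)^p\leq N(\theta)s^{p-2}(s-r)^2$. If $r>s/2$, at most two values of $\lambda$ contribute, and they satisfy $s/2<\theta\lambda<2s$. The bound then holds because $\chi_\lambda$ is Lipschitz with constant $2/(\theta\lambda)$.
\end{proof}

\begin{lemma} \label{lemA3}
Let $p>1$, and let $v\geq0$ be a bounded smooth function such that $v$ and its second derivatives are integrable. Then $Lv\in L_1$ and
\begin{equation*}
-\int v^{p-1}Lv\,dx=\cE(v,v^{p-1})\geq0.
\end{equation*}
\end{lemma}

\begin{proof}
Put $\varphi:=v^{p-1}$, which is bounded. For each $y$, a change of variables gives
\begin{align*}
&\int\varphi(x)\big(2v(x)-v(x+y)-v(x-y)\big)\,dx\\
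&\qquad=\int\big(v(x+y)-v(x)\big)\big(\varphi(x+y)-\varphi(x)\big)\,dx,
\end{align*}
and the integrand on the right is nonnegative. The $L_1$ norm of the second difference on the left is at most $C\min\{1,|y|^2\}$, where $C$ depends on $v$. We may therefore integrate with respect to $\nu(dy)/2$ and apply Fubini's theorem.
\end{proof}

\end{document}
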